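\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\VV}{\mathbb V}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathfrak H}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\covol}{covol}
\def\leq{\leqslant}
\def\geq{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Zeros and Mass of Siegel Modular Forms]
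{Zeros and Mass of Vector-Valued\\ Siegel Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the value distribution of a Siegel modular form of weight
$k_1\geq\cdots\geq k_g$ is controlled by $k_g$ alone, uniformly in the
other weights, the level and the degree $g\geq 2$. As a consequence, the
zeros of every sequence of non-zero forms with $k_g/k_1\to0$ become
equidistributed, at a rate that is optimal up to a logarithm. For cuspidal
Hecke eigenforms of degree two and weight $(j,k)$ with $k$ fixed, we prove
that the Petersson masses of any two relatively compact open sets are
comparable, uniformly in $j$.
\end{abstract}

\maketitle

\begin{section}{Introduction}
A vector-valued Siegel modular form is a section of a bundle made from the
Hodge bundle $\EE$. It is also a section of a line bundle on the bundle of
flags in $\EE$, and there it has a divisor. One would like to know where
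this divisor lies, and where the form is large, when the weight grows.

Consider first elliptic modular forms. The powers of $E_4$ show that some
hypothesis is needed. For cuspidal Hecke eigenforms the mass becomes
equidistributed by the theorem of Holowinsky and Soundararajan \cite{HS},
and therefore so do the zeros, by Rudnick \cite{Rudnick}. Marshall
\cite{Marshall} extended both statements to Hilbert modular forms.

Consider next scalar-valued forms of higher degree. Mass equidistribution
for eigenforms is here a conjecture of Cogdell and Luo \cite{CL}. The tools
of \cite{HS}, a triple product formula and multiplicative Fourier
coefficients, are not available. J\"a\"asaari, Lester and Saha \cite{JLS}
proved equidistribution of mass and zeros for Saito--Kurokawa lifts under
the Generalized Riemann Hypothesis. For zeros of random forms see
\cite{SZ,DMS}.

Finally, consider vector-valued forms of degree two and weight $(j,k)$, that
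is, sections of $\Sym^j(\EE)\otimes\det(\EE)^k$. Cl\'ery and van der Geer
\cite{CvdG}, following \cite{vdGK}, construct such forms in level two from
sixteen tautological divisors on $\PP(\EE)$, and describe all the others by
invariant theory. The forms whose divisor is made up of the tautological
ones satisfy $k\geq j/2$. In fact, $k/j$ stays away from $0$ in any finitely
generated subring of the ring of modular forms. But for fixed $k\geq5$ and
even $j$ the dimension of the space of cusp forms grows like $j^3$
\cite{Tsushima}, and the whole ring is not finitely generated, as Grundh
observed \cite[p.~234]{BGHZ}.

\smallskip

This paper is about the forms for which $k/j$ is small, and their analogues
in all degrees. They lie beyond every finite set of generators, but it turns
out that their divisors have almost no freedom.

Let $F\neq0$ be a modular form of degree $g\geq2$, of any level, and of
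weight $k_1\geq\cdots\geq k_g>0$. Let $|f|$ be its pointwise norm on the
flag bundle and let $m$ be a median of $|f|$ for the invariant probability
measure $\mu$. Our first result, Theorem~\ref{values}, says that for all
$s>0$
$$
\mu\{|f|\leq e^{-k_gs}m\}\leq 4/s,\qquad
\mu\{|f|\geq e^{k_gs}m\}\leq 8e^{-s/2}\, .
$$
The other weights, the degree and the level do not enter.

We deduce in Theorem~\ref{zeros} that the divisor $Z_F$ satisfies, as a
current,
$$
[Z_F]=k_1\omega_1+\cdots+k_g\omega_g+O\bigl(k_g\log(2k_1/k_g)\bigr)\, ,
$$
where the $\omega_i$ are the Chern forms of the tautological line bundles.
So \emph{the zeros of every sequence of non-zero forms with $k_g/k_1\to0$
become equidistributed.} The forms need not be eigenforms, cusp forms, lifts
or random. The error term is optimal apart from the logarithm.

For eigenforms of degree two we also control the Petersson mass. We show in
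Theorem~\ref{mass} that for fixed $k$, for a compact set $\Omega$ and a
non-empty open set $U$ in $\mathcal A_2[N]$, one has
$$
\int_\Omega\|F\|^2\leq c\int_U\|F\|^2
$$
for all cuspidal eigenforms of weight $(j,k)$, with $c$ independent of $j$.
The Hecke operators at a single prime suffice. In particular, \emph{every
non-zero quantum limit has full support.} This is an analogue of the theorem
of Dyatlov and Jin \cite{DJ} for eigenfunctions on hyperbolic surfaces. We
do not prove that the limits are uniform or that no mass escapes to the
cusps, and the scalar-valued conjecture of \cite{CL} is outside the range of
our method.

\smallskip

All of this comes from a foliation of the flag bundle by holomorphic discs
on which $F$ has weight $k_g$. A form can vary only slowly along these
discs, while a spectral gap says that the discs spread quickly over the
whole space. The qualitative model is the proof, by the maximum principle on
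dense leaves, that certain classes on a complex torus contain only one
positive current \cite[\S1.2]{SSV}. The passage from a spectral gap to
concentration goes back to Gromov and Milman \cite{GM}, and the passage from
potentials to zeros is that of \cite{SZ,Rudnick}. For eigenforms we combine
Ratner's theorem, which Nelson and Venkatesh \cite{NV} also apply to limits
of automorphic forms, with the idea of Rudnick and Sarnak \cite{RS} of
isolating one term of a Hecke relation.

In the last section we return to level two. There the criterion of
\cite{CvdG} turns the theorem on zeros into a statement about hypersurfaces
in $\PP^4$ with sixteen multiple points.
\end{section}

\tableofcontents

\begin{section}{Modular forms on the flag bundle}
Let $g\geq2$, let $G={\rm Sp}(2g,\RR)$ and let $\Gamma$ be a subgroup of
finite index in ${\rm Sp}(2g,\ZZ)$. We put $X=\Gamma\backslash G$ and write
$\mu$ for its invariant probability measure. For
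$x=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in G$ and
$\tau\in\HH_g$ we set $J(x,\tau)=c\tau+d$. The base point $o=i1_g$ of
$\HH_g$ has stabilizer $K\cong{\rm U}(g)$, with diagonal torus $T$.

Let $\rho$ be the irreducible representation of ${\rm GL}_g(\CC)$ of highest
weight $k_1\geq\cdots\geq k_g$. Throughout the paper we write
$$
k=k_g\, .
$$
Fix a ${\rm U}(g)$-invariant inner product and a highest weight vector
$v_\rho$ of length $1$. To a non-zero modular form $F$ of weight $\rho$ on
$\Gamma$ we attach the function
$$
f(x)=\bigl\langle\rho(J(x,o))^{-1}F(xo),v_\rho\bigr\rangle
$$
on $X$. It is real analytic, and it is not identically zero because $\rho$
is irreducible. Its zero set therefore has measure zero. By Schur
orthogonality, the mean of $|f|^2$ over $xK$ is $\|F(xo)\|^2/\dim\rho$,
where $\|\cdot\|$ is the pointwise Petersson norm.

Let $B\subset{\rm GL}_g(\CC)$ be the group of lower triangular matrices. The
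holomorphic function
$(\tau,h)\mapsto\langle\rho(h)^{-1}F(\tau),v_\rho\rangle$ is multiplied by
$\prod b_{ii}^{-k_i}$ when $h$ is replaced by $hb$ with $b\in B$. Thus it is
a section of a line bundle
$\mathcal L_1^{k_1}\otimes\cdots\otimes\mathcal L_g^{k_g}$ on
$$
Y=\HH_g\times{\rm GL}_g(\CC)/B=G/T\, .
$$
The quotient $\Gamma\backslash Y$ is the flag bundle of $\EE$. The
$\mathcal L_i$ have $G$-invariant metrics, with Chern forms $\omega_i$, for
which the norm of this section is $|f|$. If $Z_F$ is its divisor, the
Poincar\'e--Lelong formula reads
\begin{equation}\label{PL}
[Z_F]-\sum_{a=1}^g k_a\omega_a=\frac{i}{\pi}\,\partial\bar\partial\log|f|\, .
\end{equation}

\begin{example}
For $g=2$ the flag bundle is $\PP(\EE)$, with $\mathcal L_1=\mathcal O(1)$
and $\mathcal L_1\otimes\mathcal L_2=\det(\EE)$. Weight $(j,k)$ means
$(k_1,k_2)=(j+k,k)$. If $F(\tau)\neq0$, the divisor $Z_F$ meets the fibre
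over $\tau$ in the $j$ roots of the binary form $F(\tau)$.
\end{example}

We now describe the discs. Let $L\cong{\rm SL}_2(\RR)$ be the subgroup of
$G$ that acts on the coordinates with indices $g$ and $2g$ and fixes the
others. For $z\in\HH_1$ let $l_z\in L$ be the upper triangular matrix with
positive diagonal that sends $i$ to $z$. Then $l_zo$ is the point
$\tau_z={\rm diag}(i,\ldots,i,z)$, and
$J(l_z,o)={\rm diag}(1,\ldots,1,({\rm Im}\,z)^{-1/2})$. The cocycle relation
gives
\begin{equation}\label{disc}
|f(xl_z)|=({\rm Im}\,z)^{k/2}\,|\phi_x(z)|,\qquad
\phi_x(z)=\bigl\langle\rho(J(x,\tau_z))^{-1}F(x\tau_z),v_\rho\bigr\rangle .
\end{equation}
The function $\phi_x$ is holomorphic on $\HH_1$, and only the smallest
weight appears in the factor in front of it.

Let $h$ be a smooth function on $X$ that is invariant under
${\rm SO}(2)=L\cap T$. We write $\Delta h(x)$ and $|\nabla h|(x)$ for the
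Laplacian and the length of the gradient of $z\mapsto h(xl_z)$ at $z=i$,
taken in the metric of curvature $-1$. Their values at a general $z$ are
then $\Delta h(xl_z)$ and $|\nabla h|(xl_z)$. The Laplacian of
$\log{\rm Im}\,z$ is $-1$. So by \eqref{disc} the function $u=\log|f|$
satisfies
\begin{equation}\label{laplace}
\Delta u=-k/2\qquad\text{wherever } f\neq0\, .
\end{equation}
\end{section}

\begin{section}{A bound for the variance}
We need one fact from representation theory. Let $\pi$ be a unitary
representation of $G$ without invariant vectors. Since $g\geq2$, its
$K$-finite matrix coefficients are bounded on $L$ by a multiple of the
Harish-Chandra function $\Xi$ of ${\rm SL}_2(\RR)$. This goes back to Howe
\cite{Howe}; it is \cite[Theorem~1.1]{Oh} applied to the highest root. By
\cite[Theorems 1 and 2]{CHH} the restriction of $\pi$ to $L$ is therefore
tempered, and
\begin{equation}\label{tempered}
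|\langle\pi(l)h,h\rangle|\leq\Xi(l)\,\|h\|^2\qquad(l\in L)
\end{equation}
for every vector $h$ that is fixed by ${\rm SO}(2)$.

We write $\Var(h)=\int h^2d\mu-(\int h\,d\mu)^2$.

\begin{lemma}\label{poincare}
If $h$ is a bounded smooth real function on $X$ that is invariant under
${\rm SO}(2)$, then $\Var(h)\leq4\int|\nabla h|^2d\mu$.
\end{lemma}
\begin{proof}
We may assume that $\int h\,d\mu=0$. Let $D$ be the derivative along the
flow $a_r={\rm diag}(e^{r/2},e^{-r/2})\in L$, which has unit speed in
$\HH_1$. Averaging over ${\rm SO}(2)$ gives
$\|Dh\|_2^2=\frac12\int|\nabla h|^2d\mu$. We apply \eqref{tempered} to the
orthogonal complement of the constants in $L^2(X)$ and find
$$
2\bigl(1-\Xi(a_r)\bigr)\|h\|_2^2\leq\|h(\,\cdot\,a_r)-h\|_2^2
\leq r^2\|Dh\|_2^2=\frac{r^2}{2}\int|\nabla h|^2d\mu\, .
$$
Now $\Xi$ is the radial eigenfunction of the Laplacian with eigenvalue
$-1/4$, so $\Xi(a_r)=1-r^2/16+O(r^4)$. Let $r$ tend to $0$.
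\end{proof}

When $h$ is a function of $u=\log|f|$, the right hand side in
Lemma~\ref{poincare} can be computed exactly.

\begin{proposition}\label{variance}
Let $\varphi:\RR\to\RR$ be continuous and piecewise smooth with
$\varphi'\in L^1(\RR)\cap L^2(\RR)$. Then
$$
\Var\bigl(\varphi(u)\bigr)\leq
2k\int_{\RR}\varphi'(t)^2\,\mu\{u>t\}\,dt\, .
$$
\end{proposition}
\begin{proof}
By approximating $\varphi'$ in $L^1\cap L^2$ we may assume that it is smooth
with compact support. Put
$$
\Phi(s)=\int_{-\infty}^s(s-t)\,\varphi'(t)^2\,dt,\qquad
h=\varphi(u),\qquad H=\Phi(u)\, .
$$
The functions $h$ and $H$ are constant near the zeros of $f$, so they are
smooth on $X$. By \eqref{laplace} we have everywhere
\begin{equation}\label{deltaH}
\Delta H=|\nabla h|^2-\frac k2\,\Phi'(u)\, .
\end{equation}
In particular $\Delta H$ is bounded below.

The function $H$ is integrable. Indeed, it is at most a constant times
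$1+\max(u,0)$. By the Koecher principle the finitely many translates of $F$
under ${\rm Sp}(2g,\ZZ)$ are bounded on a Siegel set. There $u$ is therefore
at most a constant times $\log(2+{\rm Tr}\,{\rm Im}\,\tau)$, which is
integrable.

Choose a smooth function $\chi\geq0$ on $\HH_1$ with compact support and
integral $1$ for the hyperbolic area $dA$. For each $x$ Green's formula
gives
$$
\int_{\HH_1}(\Delta H)(xl_z)\,\chi(z)\,dA
=\int_{\HH_1}H(xl_z)\,\Delta\chi(z)\,dA\, .
$$
We integrate this over $X$ and use the invariance of $\mu$. Tonelli's
theorem applies on the left and Fubini's on the right, and we get
$\int\Delta H\,d\mu=\int H\,d\mu\cdot\int\Delta\chi\,dA=0$. Hence
\eqref{deltaH} yields
$$
\int|\nabla h|^2d\mu=\frac k2\int\Phi'(u)\,d\mu
=\frac k2\int_{\RR}\varphi'(t)^2\,\mu\{u>t\}\,dt\, ,
$$
and we conclude by Lemma~\ref{poincare}.
\end{proof}

\begin{remark}\label{vanishing}
The proposition shows that $k\geq0$, and that $|f|$ is constant if $k=0$. In
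the latter case the section has no zeros on the flag variety, so all $k_i$
are zero. This recovers a classical vanishing theorem, see
\cite{Weissauer}. From now on we assume $k>0$.
\end{remark}
\end{section}

\begin{section}{The distribution of values}
We choose a median of $|f|$, that is, a number $m>0$ such that both
$\{|f|\leq m\}$ and $\{|f|\geq m\}$ have measure at least $1/2$.

\begin{theorem}\label{values}
Let $F$ be a non-zero modular form of degree $g\geq2$ on $\Gamma$ with
smallest weight $k>0$.
\begin{enumerate}
\item For $0<q<2/k$ the function $|f|^q$ is integrable and
$$
\int|f|^q\,d\mu\leq\frac{1}{1-qk/2}\Bigl(\int|f|^{q/2}\,d\mu\Bigr)^2 .
$$
\item For every $s>0$ we have
$$
\mu\{|f|\leq e^{-ks}m\}\leq 4/s\quad\text{and}\quad
\mu\{|f|\geq e^{ks}m\}\leq 8e^{-s/2}\, .
$$
\end{enumerate}
\end{theorem}
\begin{proof}
Put $\theta=qk/2$ and $h_R=\min(|f|^{q/2},R)$. For
$\varphi(t)=\min(e^{qt/2},R)$ the integral in Proposition~\ref{variance}
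equals $\frac q4\int h_R^2\,d\mu$. Therefore
$\Var(h_R)\leq\theta\|h_R\|_2^2$, that is,
\begin{equation}\label{reverse}
\sqrt{1-\theta}\,\|h_R\|_2\leq\|h_R\|_1\, .
\end{equation}
Choose $R_0$ with $\mu\{|f|^{q/2}>R_0\}\leq(1-\theta)/4$. By Cauchy--Schwarz
and \eqref{reverse} we have $\|h_R\|_1\leq R_0+\frac12\|h_R\|_1$. So the
norms in \eqref{reverse} stay bounded as $R\to\infty$, and (1) follows by
monotone convergence.

Now take $q=1/(2k)$ and $h=|f|^{q/2}$, so that $\theta=1/4$. The mean of $h$
is at least $\frac{\sqrt3}{2}\|h\|_2$ and its standard deviation is at most
$\frac12\|h\|_2$. A median differs from the mean by at most the standard
deviation. Hence $m^{q/2}\geq\frac{\sqrt3-1}{2}\|h\|_2$, and so
\begin{equation}\label{moment}
\int(|f|/m)^{1/(2k)}\,d\mu\leq8\, .
\end{equation}
Markov's inequality gives the second estimate in (2).

For the first estimate let $\varphi$ be $0$ up to $\log m-ks$, equal to $ks$
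from $\log m$ on, and linear in between. Put
$\alpha=\mu\{|f|\leq e^{-ks}m\}$. Then $\varphi(u)$ vanishes on a set of
measure $\alpha$ and equals $ks$ on a set of measure at least $1/2$. So its
variance is at least $\alpha(ks)^2/2$. By Proposition~\ref{variance} the
variance is at most $2k\cdot ks$. Thus $\alpha\leq4/s$.
\end{proof}
\end{section}

\begin{section}{The distribution of zeros}
So far we have used holomorphy only along the discs. The bound $4/s$ just
fails to be integrable, and holomorphy in the other directions allows us to
cut it off.

\begin{proposition}\label{potential}
For every compact set $\Omega\subset X$ there is a constant $c$, depending
only on $\Gamma$ and $\Omega$, such that for all non-zero $F$ both
$$
\sup_\Omega\,\log(|f|/m)\qquad\text{and}\qquad
\int_\Omega\bigl|\log(|f|/m)\bigr|\,d\mu
$$
are at most $c\,k\log(2k_1/k)$.
\end{proposition}
\begin{proof}
Put $\kappa=k_1/k\geq1$ and view $w=k^{-1}\log(|f|/m)$ as a function on $Y$,
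which has dimension $n=g^2$. Consider a holomorphic chart of $Y$ that
contains the closure of $B_4$, where $B_r\subset\CC^n$ is the ball of radius
$r$. Finitely many of the balls $B_1$ cover the image of $\Omega$ in
$\Gamma\backslash Y$, so it suffices to treat one of them. We let $c$ denote
various constants that depend only on the chart and on $\Gamma$.

The map $B_4\to\Gamma\backslash Y$ has fibres of bounded size.
Theorem~\ref{values} and \eqref{moment} thus give, for Lebesgue measure,
\begin{equation}\label{chart}
\int_{B_4}e^{w/2}\leq c,\qquad{\rm vol}\{z\in B_4:w(z)\leq-s\}\leq c/s\, .
\end{equation}
On $B_4$ we have $\log|f|=\log|\sigma|-\sum k_a\psi_a$ with $\sigma$
holomorphic and with fixed smooth functions $\psi_a$. As $0<k_a\leq k_1$,
there is a constant $c_0$ such that $w+c_0\kappa|z-z_0|^2$ is
plurisubharmonic on $B_4$ for every $z_0$.

Let $z_0\in B_3$. We apply the sub-mean value inequality on the ball of
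radius $\kappa^{-1/2}$ around $z_0$, followed by Jensen's inequality and
\eqref{chart}. This gives
$$
w(z_0)\leq c_0+2\log(c\,\kappa^{n})\leq c\log(2\kappa)\, ,
$$
which is the first assertion.

It follows that the plurisubharmonic functions $w/\kappa+c_0|z|^2$ are
uniformly bounded above on $B_3$. Their suprema over $B_1$ are uniformly
bounded below, by the second part of \eqref{chart} with a large fixed $s$.
Such a family is bounded in $L^2(B_1)$, see
\cite[Theorems 3.2.12 and 4.1.8]{Hormander}. Therefore
$\int_{B_1}w^2\leq c\kappa^2$, and we obtain
$$
\int_{B_1}\max(-w,0)\leq{\rm vol}(B_1)+\int_1^{\kappa^2}\frac cs\,ds
+\kappa^{-2}\int_{B_1}w^2\leq c\log(2\kappa)\, .
$$
Together with the upper bound for $w$ this is the second assertion.
\end{proof}

Let $\eta$ be a test form on $Y$. By \eqref{PL}, the value of
$[Z_F]-\sum k_a\omega_a$ on $\eta$ is the integral of $\log(|f|/m)$ against
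$\frac i\pi\partial\bar\partial\eta$. So Proposition~\ref{potential} gives
the following theorem.

\begin{theorem}\label{zeros}
Let $\eta$ be a smooth compactly supported form of bidegree
$(g^2-1,g^2-1)$ on $Y$. There is a constant $c=c(\Gamma,\eta)$ such that
every non-zero modular form $F$ on $\Gamma$ of weight
$k_1\geq\cdots\geq k_g>0$ satisfies
$$
\Bigl|\int_{Z_F}\eta-\sum_{a=1}^gk_a\int_Y\omega_a\wedge\eta\Bigr|
\leq c\,k_g\log(2k_1/k_g)\, .
$$
In particular, $k_1^{-1}([Z_F]-\sum k_a\omega_a)$ tends weakly to $0$ along
every sequence of non-zero forms with $k_g/k_1\to0$.
\end{theorem}

\begin{remark}
Apart from the logarithm the error term cannot be improved. Let $\chi$ be a
fixed non-constant scalar-valued form. Choose $\eta$ such that the
difference inside the absolute value equals $1$ for $\chi$. This difference
is additive in products. So for any $F$ it has absolute value at least
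$k_g/2$ for one of the two forms $F$ and $\chi^{k_g}F$, and their smallest
weights are comparable. The powers of a single form show that the condition
$k_g/k_1\to0$ cannot be dropped.
\end{remark}

\begin{example}
Let $g=2$ and $j>0$. If $F(\tau)\neq0$, let $\nu_\tau$ be the probability
measure on $\PP(\EE_\tau)$ given by the $j$ roots of $F(\tau)$. Let
$\sigma_\tau$ be the Fubini--Study probability measure of the Hodge metric.
We apply \eqref{PL} in each fibre and then use Proposition~\ref{potential}.
For a smooth compactly supported function $\psi$ on $Y$ this gives
$$
\int_{\HH_2}|\nu_\tau(\psi)-\sigma_\tau(\psi)|\,d\tau
\leq c(\Gamma,\psi)\,\frac kj\,\log\Bigl(2+\frac jk\Bigr)\, ,
$$
where $d\tau$ is the invariant measure. Thus, if $k/j$ is small, the roots
of the binary form $F(\tau)$ are evenly spread over the sphere for most
$\tau$.
\end{example}

\begin{corollary}\label{remez}
Let $\Omega\subset X$ be compact and let $E\subset X$ be any set of measure
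$\epsilon>0$. With $c$ as in Proposition~\ref{potential} we have
$$
\sup_\Omega|f|^2\leq(2k_1/k)^{2ck}\,e^{16k/\epsilon}\,
\frac2\epsilon\int_E|f|^2d\mu\, .
$$
\end{corollary}
\begin{proof}
By Theorem~\ref{values} with $s=8/\epsilon$ we have
$|f|\geq e^{-8k/\epsilon}m$ on at least half of $E$. Now apply
Proposition~\ref{potential}.
\end{proof}

For fixed $k$ the loss is polynomial in $k_1$. In the next two sections we
remove it for eigenforms of degree two, with $E$ open and the supremum
replaced by the integral over $\Omega$.
\end{section}

\begin{section}{Lattices and their neighbours}
From now on $g=2$. Let $V=\RR^4$ be the space of row vectors with its
standard symplectic form and Euclidean length. A point $x\in X$ defines the
lattice $\Lambda_x=\ZZ^4x$, which is self-dual for the symplectic form. We
write $V=V_1\oplus V_2$, where $L$ fixes the plane $V_1$ pointwise and acts
as ${\rm SL}(V_2)$ on $V_2$. Let $e$ be the endomorphism that is $-1$ on
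$V_1$ and $1$ on $V_2$. For a discrete subgroup $M$ of $V$ we denote its
first two successive minima by $\lambda_1(M)\leq\lambda_2(M)\leq\infty$.

We first determine which closed sets can be unions of discs. We use three
results on unipotent flows. Fix a unipotent one-parameter subgroup $(n_t)$
of $L$.

\begin{enumerate}
\item[(R)] The closure of an $L$-orbit in $X$ is the support of an
$L$-invariant ergodic probability measure (Ratner \cite{Ratner}). By the
Mautner phenomenon this measure is also ergodic for $(n_t)$.
\item[(KM)] There are absolute constants $c,\alpha>0$ with the following
property. Suppose that every primitive subgroup $M\subset\Lambda_x$
satisfies $\covol(Mn_t)\geq1$ for some $t\in[0,t_0]$. Then
$\lambda_1(\Lambda_xn_t)<\epsilon$ holds for a proportion at most
$c\epsilon^\alpha$ of the $t\in[0,t_0]$ (Kleinbock and Margulis
\cite[Theorem~5.2]{KM}).
\item[(MS)] Suppose that $(n_t)$-invariant ergodic probability measures
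$\mu_r$ converge to a probability measure $\mu_\infty$. Then $\mu_\infty$ is
the invariant measure on a closed orbit $xH$ of a closed connected subgroup
$H$, and it is ergodic for a subgroup of $H$ generated by unipotent
one-parameter subgroups. Moreover, there are $g_r\to1$ in $G$ with
$\supp\mu_r\subset xHg_r$ for large $r$ (Mozes and Shah
\cite[Theorem~1.1]{MS}).
\end{enumerate}

\begin{proposition}\label{closed}
Let $S\neq X$ be a closed $L$-invariant subset of $X$. There is a constant
$C$ such that every $x\in S$ has one of the following properties:
\begin{enumerate}
\item[(a)] $\Lambda_x\cap V_1\neq0$ and $\lambda_1(\Lambda_x\cap V_1)\leq C$;
\item[(b)] $\Lambda_x\cap V_1=0$, and $te$ preserves $\Lambda_x$ for some
$0<t\leq C$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $V'$ be the $5$-dimensional space of endomorphisms of $V$ that have
trace zero and are self-adjoint for the symplectic form. Put
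$\VV=V\oplus V'$. A point $x$ defines the lattice
$\VV_x=\Lambda_x\oplus(V'\cap{\rm End}\,\Lambda_x)$, and $\VV_{xg}=\VV_xg$.
The $L$-fixed vectors of $\VV$ form the space $V_1\oplus\RR e$. We claim
that the lattices $\VV_x$ with $x\in S$ contain non-zero $L$-fixed vectors
of bounded length.

We use the following observation twice. If a vector lies in $\VV_y$ for all
$y$ in an $L$-orbit, then its own $L$-orbit is discrete, so it is fixed by
$L$. The same holds for the exterior powers of $\Lambda_y$.

Suppose the claim is false. For each $r\geq2$ choose $x_r\in S$ such that
the non-zero $L$-fixed vectors of $\VV_{x_r}$ have length greater than $r$.
Let $\mu_r$ be the measure on $\overline{x_rL}$ given by (R).

We first show that the sequence $\mu_r$ is tight. Choose $y\in\supp\mu_r$
whose forward orbit under $(n_t)$ is equidistributed for $\mu_r$. An
$(n_t)$-fixed vector of an exterior power of $\Lambda_y$ then lies in the
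corresponding lattice at every point of $\supp\mu_r$. This has two
consequences: $\lambda_1(\Lambda_y\cap V_1)>r$, and every primitive subgroup
$M\subset\Lambda_y$ with $(n_t)$-invariant span has $L$-invariant span. An
$L$-invariant subspace lies in $V_1$ or contains $V_2$. So $M$ or its
symplectic complement in $\Lambda_y$ lies in $V_1$. These two have the same
covolume, which is therefore at least $1$. For all other primitive $M$ the
function $\covol(Mn_t)^2$ is a non-constant polynomial, and only finitely
many of them have covolume less than $1$. Hence (KM) applies for large
$t_0$, and $\mu_r\{\lambda_1<\epsilon\}\leq c\epsilon^\alpha$.

After passing to a subsequence we can apply (MS). The limit is $L$-invariant
and supported in $S$, so $L\subset H\neq G$. The stabilizer $H_x$ of $x$ is
a lattice in $H$, so $H$ is unimodular. The isotypic decomposition of
${\rm Lie}(G)=\Sym^2V$ under $L$ shows that
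$$
{\rm Lie}(H)=\Sym^2V_2\oplus(V_2\otimes V_0)\oplus\mathfrak q
\qquad\text{with } V_0\subset V_1,\quad\mathfrak q\subset\Sym^2V_1\, .
$$
We have $V_0\neq V_1$, because otherwise the first two summands generate
${\rm Lie}(G)$. If $V_0=0$, then $H$ fixes $e$. If $V_0=\RR v$, then the
first two summands kill $v$, while $\mathfrak q$ preserves $\RR v$ and
contains $v^2$. An element of $\mathfrak q$ with eigenvalue $a$ on $v$ has
trace $4a$ on ${\rm Lie}(H)$. So $a=0$ by unimodularity, and $H$ fixes $v$.

In both cases $H_x$ fixes a non-zero vector of $\VV$. As it preserves
$\VV_x$, it fixes a non-zero $w\in\VV_x$. The image of $\mu_\infty$ under
$xh\mapsto wh$ is an $H$-invariant probability measure on $\VV$. By
Poincar\'e recurrence it is carried by the fixed vectors of each unipotent
one-parameter subgroup of $H$. By the ergodicity in (MS) the map
$xh\mapsto wh$ is thus constant. So $w\in\VV_y$ for all $y\in xH$, and for
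large $r$ we get $wg_r\in\VV_y$ for all $y\in\supp\mu_r$. Then $wg_r$ is an
$L$-fixed vector of $\VV_{x_r}$ of bounded length. This contradiction proves
the claim.

Thus for $x\in S$ either $\Lambda_x\cap V_1$ has a non-zero vector of
bounded length, or $te$ preserves $\Lambda_x$ for a bounded $t>0$. Suppose
that in the second case $M=\Lambda_x\cap V_1$ is not zero. Then the
eigenvalue $-t$ is an integer. So $\Lambda_x$ is preserved by $t-te$, which
is $2t$ times the projection onto $V_1$. Hence $M$ has rank $2$. The
projection of $\Lambda_x$ is the dual lattice $M^\vee$, so
$2tM^\vee\subset M$ and $\covol(M)\leq2t$. Thus (a) holds after enlarging
$C$.
\end{proof}

Now fix a prime $p$. A self-dual lattice $\Lambda$ has two kinds of
neighbours. Those of \emph{type $0$} are the lattices $p^{-1/2}A$ with
$p\Lambda\subset A\subset\Lambda$ and $A/p\Lambda$ Lagrangian in
$\Lambda/p\Lambda$. Those of \emph{type $1$} are the self-dual lattices that
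meet $\Lambda$ in a subgroup of index $p$. Both relations are symmetric.

\begin{definition}
Let $\Lambda$ be a neighbour of type $i$ of $\Lambda_0$. The set consisting
of $\Lambda$ and of all its neighbours of type $i$ other than $\Lambda_0$ is
called a \emph{relation set} for $\Lambda_0$.
\end{definition}

The value of an eigenform at $\Lambda_0$ will be a linear combination of its
values on any relation set. We need three ways of choosing one.

\begin{lemma}\label{neighbours}
Let $\Lambda_0$ be a self-dual lattice.
\begin{enumerate}
\item Let $v\in\Lambda_0$ be primitive. There is a relation set whose
members lie in $p^{-2}\Lambda_0$ and meet $\RR v$ inside $p\ZZ v$.
\item Let $R$ be a plane such that $M=\Lambda_0\cap R$ has rank $2$. There
is a relation set each of whose members lies in $p^{-1/2}\Lambda_0$ or in
$p^{-1}\Lambda_0$, and meets $R$ either in $p^{1/2}M$ or in a proper
subgroup of $M$ that contains $pM$.
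\item Let $a$ be a self-adjoint endomorphism of $\Lambda_0$ that is not a
scalar modulo $p$. There is a relation set none of whose members is
preserved by $a$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Extend $v$ to a symplectic basis $v,v^*,w,w^*$ of $\Lambda_0$ and let
$\Lambda$ be spanned by $pv,p^{-1}v^*,w,w^*$. Suppose that a neighbour
$\Lambda'$ of type $1$ of $\Lambda$ contains $v$. Then
$\Lambda+\Lambda'=\Lambda+\ZZ v$. This determines the dual lattice
$\Lambda\cap\Lambda'$, and hence also
$\Lambda'=(\Lambda\cap\Lambda')+\ZZ v$. So $\Lambda'=\Lambda_0$. The members
of the relation set thus do not contain $v$. They lie in $p^{-2}\Lambda_0$
and agree with $\Lambda_0$ away from $p$.

(2) The plane $M/pM$ in $\Lambda_0/p\Lambda_0$ is Lagrangian or
non-degenerate. In both cases there is a Lagrangian $A/p\Lambda_0$
transversal to it. Then $\Lambda=p^{-1/2}A$ meets $R$ in $p^{1/2}M$. A
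neighbour $p^{-1/2}A'$ of $\Lambda$ meets $R$ in a group between $pM$ and
$M$. This group is $M$ only if $A'=p\Lambda+p^{1/2}M$. So it is $M$ for only
one neighbour, which is $\Lambda_0$.

(3) Every line in $\Lambda_0/p\Lambda_0$ is an intersection of Lagrangians.
So some Lagrangian $A/p\Lambda_0$ is not preserved by $a$. The alternating
form $(v,w)\mapsto\langle v,wa\rangle$ is then non-zero, hence
non-degenerate, on this plane. This means that $A+Aa=\Lambda_0$. Take
$\Lambda=p^{-1/2}A$. Its neighbours of type $0$ have the form $p^{-1}A'$
with $pA\subset A'\subset A$ and $[A:A']=p^2$. If $a$ preserves $A'$, then
$A'\supset pA+pAa=p\Lambda_0$, so $p^{-1}A'=\Lambda_0$.
\end{proof}

We use these to increase three functions. Let $C$ be a positive number. For
a self-dual lattice $\Lambda$ we put
$$
\Psi_0(\Lambda)=\lambda_1(\Lambda)^3\,\lambda_2(\Lambda)\, .
$$
If $M=\Lambda\cap V_1$ is not zero, we put
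$$
\Psi_1(\Lambda)=\lambda_1(M)^3\min\bigl(\lambda_2(M),2p^3C\bigr)\, .
$$
Finally, if there is a $t>0$ such that $b+te$ preserves $\Lambda$ for some
$b\in\RR$, we let $\Psi_2(\Lambda)$ be the least such $t$. The domains of
$\Psi_1$ and $\Psi_2$ are stable under passing to neighbours.

\begin{lemma}\label{increase}
Let $i\in\{0,1,2\}$ and suppose that $\Psi_i(\Lambda_0)$ is defined. If
$i=0$ assume that $\lambda_1(\Lambda_0)<p^{-5}$, and if $i=1$ assume that
$\lambda_1(\Lambda_0\cap V_1)\leq C$. Then there is a relation set for
$\Lambda_0$ on which $\Psi_i\geq\sqrt3\,\Psi_i(\Lambda_0)$.
\end{lemma}
\begin{proof}
Let first $i=0$ or $i=1$. Write $\lambda_1,\lambda_2$ for the minima that
occur in $\Psi_i(\Lambda_0)$, and $\lambda_1',\lambda_2'$ for those of a
member of the relation set.

If $\lambda_2>p^3\lambda_1$, we apply Lemma~\ref{neighbours}(1) to a vector
$v$ that realizes $\lambda_1$. The relevant vectors off the line $\RR v$
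have length at least $p^{-2}\lambda_2$, and the non-zero ones on it have
length at least $p\lambda_1$. So $\lambda_1'\geq p\lambda_1$ and
$\lambda_2'\geq p^{-2}\lambda_2$, and $\Psi_i$ is multiplied by at least
$p$.

If $\lambda_2\leq p^3\lambda_1$, we apply Lemma~\ref{neighbours}(2) to the
plane $R$ spanned by vectors $v_1,v_2$ that realize the two minima. Inside
$R$ neither minimum decreases, and the covolume is multiplied by at least
$p$. For a lattice in a plane the product of the minima lies between the
covolume and $2/\sqrt3$ times the covolume. So this product is multiplied by
at least $\sqrt3$. For $i=1$ we have $R=V_1$ and $2\lambda_2\leq2p^3C$, and
the assertion follows. For $i=0$ we have $\lambda_2<p^{-2}$, so the integer
$\langle v_1,v_2\rangle$ is zero and $R$ is Lagrangian. A vector of
$\Lambda_0$ outside $R$ pairs non-trivially with $v_1$ or $v_2$, so it has
length at least $1/\lambda_2$. In a member of the relation set the vectors
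outside $R$ thus have length at least $1/(p\lambda_2)>p\lambda_2$. Hence its
first two minima are attained in $R$, and the assertion follows again.

Let $i=2$. The ring ${\rm End}(\Lambda_0)\cap(\RR+\RR e)$ is an order
$\ZZ[a]$ in a quadratic \'etale $\QQ$-algebra, where $a=b+te$ and
$t=\Psi_2(\Lambda_0)$. By the minimality of $t$ the element $a$ is not a
scalar modulo $p$. We apply Lemma~\ref{neighbours}(3). The order attached to
a member of the relation set agrees with $\ZZ[a]$ away from $p$ and does not
contain $a$. So its conductor is at least $p$ times that of $\ZZ[a]$. Within
a given algebra $\Psi_2$ is proportional to the conductor.
\end{proof}
\end{section}

\begin{section}{The mass of Hecke eigenforms}
Let $\Gamma=\Gamma_2[N]$ be the principal congruence subgroup of level $N$
and let $p$ be a prime that does not divide $N$. By an \emph{eigenform} we
mean a non-zero cusp form on $\Gamma$ that is an eigenvector of the two
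Hecke operators $T(p)$ and $T_1(p^2)$. After scaling the matrices so that
they lie in $G$, these operators are given by correspondences $T_0$ and
$T_1$ on $X$ that commute with the right action of $G$. The map
$y\mapsto\Lambda_y$ is a bijection from $T_i(x)$ onto the set of neighbours
of type $i$ of $\Lambda_x$, and the same holds for the transposed
correspondence. An eigenform satisfies
$$
\sum_{y\in T_i(x)}f(y)=\xi_i\,f(x)\qquad(x\in X)\, ,
$$
and $|\xi_i|\leq\deg T_i$ because $f$ is bounded.

Let $s\in X$. A relation set for $\Lambda_s$ lifts to a set
$\mathcal N=\{x\}\cup(T_i(x)\setminus\{s\})$ with $s\in T_i(x)$, which we
call a relation set for $s$. We solve the eigenvalue equation at $xg$ for
the term $f(sg)$. For every relatively compact open $O\subset G$ this gives
\begin{equation}\label{relation}
\int_O|f(sg)|^2\,dg\leq c(p)\max_{y\in\mathcal N}\int_O|f(yg)|^2\,dg\, .
\end{equation}

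\begin{lemma}\label{bounded}
There is a compact set $\Omega_0\subset X$ such that for every compact
$\Omega\subset X$ there is a constant $c$ with
$\int_\Omega|f|^2d\mu\leq c\int_{\Omega_0}|f|^2d\mu$ for all eigenforms of
all weights.
\end{lemma}
\begin{proof}
The set $X_0=\{x:\lambda_1(\Lambda_x)\geq p^{-5}\}$ is compact by Mahler's
criterion. Fix a relatively compact open neighbourhood $O$ of $1$ in $G$ and
put $\Omega_0=X_0\overline O$. For $s\notin X_0$ we apply \eqref{relation}
to the relation set of Lemma~\ref{increase} for $\Psi_0$. We repeat this at
the point where the maximum is attained. The function $\Psi_0$ is bounded on
$X$ by Minkowski's second theorem. So we reach $X_0$ after a number of steps
that is bounded in terms of $s$. This proves the assertion for the sets
$sO$, and finitely many of these cover $\Omega$.
\end{proof}

\begin{lemma}\label{support}
Let $F_r$ be modular forms of weight $(j_r,k)$ with $k$ fixed. Suppose that
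the measures $|f_r|^2\mu$ converge weakly to a Radon measure $\nu$ on $X$.
Then the support of $\nu$ is invariant under $L$.
\end{lemma}
\begin{proof}
Let $S$ be the support and let $x\notin S$. As $S$ is invariant under
${\rm SO}(2)$, it suffices to show that $xl_z\notin S$ for all $z\in\HH_1$.
Choose a relatively compact open neighbourhood $U$ of $x$ and a disc $D_0$
around $i$ such that the closure of $\bigcup_{z\in D_0}Ul_z$ does not meet
$S$. Let $D_1\Subset D_2\Subset\HH_1$ be any larger concentric discs. By the
three circles theorem there are $c>0$ and $0<\theta<1$ such that
$$
\int_{D_1}|\phi|^2\,dA\leq c\Bigl(\int_{D_0}|\phi|^2\,dA\Bigr)^{\theta}
\Bigl(\int_{D_2}|\phi|^2\,dA\Bigr)^{1-\theta}
$$
for all holomorphic $\phi$ on $\HH_1$. Put
$I_r(D)=\int_U\int_D|f_r(yl_z)|^2\,dA\,d\mu(y)$. By \eqref{disc} and
H\"older's inequality we get
$$
I_r(D_1)\leq c'\,I_r(D_0)^\theta\, I_r(D_2)^{1-\theta}\, .
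$$
Here $c'$ does not depend on $r$, because $k$ is fixed. Now $I_r(D_0)\to0$
and $I_r(D_2)$ is bounded, so $I_r(D_1)\to0$. By Fatou's lemma
$\nu(Ul_z)=0$ for almost all $z\in D_1$. These open sets $Ul_z$ contain all
the points $xl_{z'}$ with $z'\in D_1$.
\end{proof}

\begin{theorem}\label{mass}
Fix $N$, a prime $p\nmid N$ and an integer $k\geq1$. Let $\Omega\subset X$
be compact and let $U\subset X$ be open and non-empty. There is a constant
$c$ such that
$$
\int_\Omega|f|^2\,d\mu\leq c\int_U|f|^2\,d\mu
$$
for every $j$ and every eigenform $F\in S_{j,k}(\Gamma_2[N])$. The same
holds for the integrals of $\|F\|^2$ over subsets of $\mathcal A_2[N]$.
\end{theorem}
\begin{proof}
The last statement follows from the first by averaging over $K$. By
Lemma~\ref{bounded} we may take $\Omega=\Omega_0$. If the theorem is false,
there are eigenforms $F_r$ of weight $(j_r,k)$ with
$$
\int_{\Omega_0}|f_r|^2d\mu=1,\qquad\int_U|f_r|^2d\mu\to0\, .
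$$
By Lemma~\ref{bounded} a subsequence of the measures $|f_r|^2\mu$ converges
weakly to a Radon measure $\nu$. We have $\nu(\Omega_0)\geq1$ and
$\nu(U)=0$. So its support $S$ is neither empty nor all of $X$, and it is
$L$-invariant by Lemma~\ref{support}. Let $C$ be the constant of
Proposition~\ref{closed}.

Every relation set $\mathcal N$ for a point $s\in S$ meets $S$. Otherwise we
could choose a neighbourhood $O$ of $1$ such that $y\overline O$ misses $S$
for all $y\in\mathcal N$, and \eqref{relation} would give $\nu(sO)=0$.

Let $S_1$ be the set of $s\in S$ with $\Lambda_s\cap V_1\neq0$. By
Proposition~\ref{closed} we have $\lambda_1(\Lambda_s\cap V_1)\leq C$ on
$S_1$, so $\Psi_1$ is bounded there. But by Lemma~\ref{increase} and the
previous paragraph, for each point of $S_1$ there is another one at which
$\Psi_1$ is at least $\sqrt3$ times as large. Hence $S_1$ is empty.

So all points of $S$ have property (b) of Proposition~\ref{closed}, and
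$\Psi_2$ is defined and bounded on $S$. The same argument with $\Psi_2$
shows that $S$ is empty. This is a contradiction.
\end{proof}

A non-zero weak limit gives positive mass to some relatively compact open
set. Theorem~\ref{mass} then bounds from below its mass on every closed
ball, and we obtain the following.

\begin{corollary}
Let $F_r\in S_{j_r,k}(\Gamma_2[N])$ be eigenforms of Petersson norm $1$,
with $k$ fixed. Every non-zero weak limit of the measures
$\|F_r\|^2\,d\tau$ on $\mathcal A_2[N]$ has full support.
\end{corollary}
\end{section}

\begin{section}{Level two and sixteen points}
In level two the theorem on zeros can be stated without modular forms. Let
$j$ be even and put $d=k+j/2$. By \cite[Section 6 and Criterion 7.4]{CvdG}
the space $M_{j,k}(\Gamma_2[2])$ is a space of covariants
$\mathcal C(l_1,\ldots,l_6;x)$ of six binary linear forms, of degree $d$ in
each $l_i$ and of degree $j$ in $x=(x_1,x_2)$. It is cut out by one
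condition for each of the ten partitions of $\{1,\ldots,6\}$ into triples
$I$ and $I'$: the substitution
\begin{equation}\label{substitution}
l_i=a_ix_1+tb_ix_2\quad(i\in I),\qquad l_i=ta_ix_1+b_ix_2\quad(i\in I')
\end{equation}
must make $\mathcal C$ divisible by $t^d$.

Let $\PP^4$ be the space of lines in $\CC^6/\CC(1,\ldots,1)$, with
coordinates $z_1,\ldots,z_6$ on $\CC^6$. It contains the six points
$\varepsilon_i$ given by the basis vectors and the ten points
$\varepsilon_I=\varepsilon_{I'}$ given by the sums of three distinct basis
vectors.

\begin{proposition}
The space $M_{j,k}(\Gamma_2[2])$ is isomorphic to the space of forms of
degree $2d+k$ on $\PP^4$ that have multiplicity at least $d+k$ at the six
points $\varepsilon_i$ and at least $d$ at the ten points $\varepsilon_I$.
\end{proposition}
\begin{proof}
Let $P(z)$ be the value of $\mathcal C$ at $l_i=z_ix_1+x_2$ and $x=(0,1)$.
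We use the classical correspondence between covariants and highest weight
vectors. It identifies the covariants of the given degrees with the
translation invariant forms $P$ of degree $3d-j/2=2d+k$ that have degree at
most $d$ in each $z_i$. The last condition says that $P$ has multiplicity at
least $d+k$ at $\varepsilon_i$. The covariant is recovered by
$$
\mathcal C(l;x)=\prod_il_i(x)^d\cdot
P\Bigl(\frac{l_1(y)}{l_1(x)},\ldots,\frac{l_6(y)}{l_6(x)}\Bigr),
\qquad y=(1/x_2,0)\, .
$$
Under \eqref{substitution} the product in front does not vanish at $t=0$.
The arguments of $P$ become
$$
\frac{1}{x_1x_2}-\frac{b_i}{a_ix_1^2}\,t+O(t^2)\quad(i\in I),\qquad
\frac{a_i}{b_ix_2^2}\,t+O(t^2)\quad(i\in I')\, .
$$
This is an arc through $\varepsilon_I$ with general tangent direction. So
the order of $\mathcal C$ in $t$ is the multiplicity of $P$ at
$\varepsilon_I$.
\end{proof}

\begin{example}
The form $\chi_{6,3}$ of \cite[Example 7.5]{CvdG} corresponds to
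$\prod_{a<b}(z_a-z_b)$. This has degree $15$, multiplicity $10$ at the six
points and multiplicity $6$ at the ten points. For $k=0$ and $d>0$ the
linear system is empty, by Remark~\ref{vanishing}.
\end{example}

The complement in $\PP^4$ of the fifteen hyperplanes $z_a=z_b$ parametrizes
six distinct points of a projective line together with a seventh point at
infinity. It is thus the open part of $\PP(\EE)$ over $\mathcal M_2[2]$ that
avoids the six Weierstrass divisors, and there $Z_F$ is given by $P=0$.
Theorem~\ref{zeros} now takes the following form.

\begin{corollary}
Let $Z_r\subset\PP^4$ be any hypersurfaces of degree $2d_r+k_r$ with
multiplicity at least $d_r+k_r$ at the six points and at least $d_r$ at the
ten points, where $k_r>0$ and $k_r/d_r\to0$. Then on the complement of the
fifteen hyperplanes the currents $[Z_r]/\deg Z_r$ converge to one and the
same smooth form, namely the Chern form $\omega_1$ of the Hodge metric on
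$\mathcal O_{\PP(\EE)}(1)$.
\end{corollary}
\end{section}

\end{document}
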